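\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\lar}{\longrightarrow}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\af}{{\mathbb A}}
\newcommand{\hh}{{\mathbb H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\NN}{{\mathcal N}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Supp}{Supp}
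\def\demo{\noindent{\bf Proof. }}

\begin{document}

\title{Ideals whose normal module is free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Normal module, complete intersection, finite projective dimension, Aluffi algebra, normal bundle, space curve}

\begin{abstract}
Let $J$ be an ideal of finite projective dimension in a Noetherian local ring $R$. Vasconcelos conjectured in 1985 that $J$ is generated by a regular sequence as soon as its normal module has finite projective dimension over $R/J$. We prove this when the normal module is free, with no restriction on $R$ or on $R/J$. The whole conjecture follows when $R/J$ has depth at most two.

As a consequence, a projectively normal variety whose normal bundle is a sum of line bundles $\OO(d_i)$ is a complete intersection, in any codimension and characteristic. We also answer in the negative the question whether every smooth connected space curve with normal bundle $\OO(a)\oplus\OO(b)$ is a complete intersection. There are counterexamples over every algebraically closed field, among them one of degree $12$ and genus $13$.
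\end{abstract}

\maketitle

\section*{Introduction}

In \cite{RS}, Ramos and Simis carried Aluffi's quasi-symmetric algebra \cite{aluffi} over to modules, and chose the normal module $N=\Hom_{R/J}(J/J^2,R/J)$ of an ideal $J\subset R$ as one of two test cases. They leave complete intersections aside, because there $N$ is free and nothing remains to be computed. Whether any other ideal can have a free normal module is an older and more basic question.

Suppose that $R$ is local and that $J$ has finite projective dimension. For the conormal module the matter is settled. Ferrand \cite{Fe} and Vasconcelos \cite{V1} proved that $J$ is generated by a regular sequence if $J/J^2$ is free over $R/J$, and Briggs \cite{Br} proved that finite projective dimension is enough. Vasconcelos conjectured in \cite[p.~373]{V2} that the same holds with $N$ in place of $J/J^2$. This does not follow formally, since a module with a free dual need not be free once the ring has depth two. Dey, Holanda and Miranda-Neto \cite{DHM} confirmed the conjecture for Cohen--Macaulay quotients under an extra depth hypothesis on the conormal module or on the module of differentials. To our knowledge the case where $N$ is free has been open, even for a two-dimensional Gorenstein quotient of a regular local ring.

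The question has a projective counterpart. Say that the normal bundle of $X\subset\pp^n$ is {\em split} if it is a direct sum of line bundles of the form $\OO_X(d_i)$. Must $X$ then be a complete intersection? The answer is yes for smooth complex varieties of codimension at most $n/2$, by Faltings \cite{Fa}; see also Basili--Peskine \cite{BP}, B\u adescu \cite{Ba} and Halic \cite{Ha}. Curves in $\pp^3$ lie outside this range. For them the problem is studied in \cite{BE} and \cite{El}, and we know of no earlier solution.

The goal of this paper is to settle the free case of the conjecture and the problem on space curves. The first answer is positive and the second is negative. We do not prove the conjecture in full: it remains open when $N$ has finite positive projective dimension, which forces $\depth R/J\geq 3$.

Here is an account of the sections.

The first section fixes the notation and collects the tools. Its two lemmas are adaptations of the acyclicity lemma of Peskine and Szpiro \cite{PS} and of the argument of \cite{V1}.

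The second section contains the main result, Theorem~\ref{main}: {\em an ideal of finite projective dimension with free normal module is generated by a regular sequence.} Each element of $N$ acts on $\Tor^R(R/J,-)$, lowering degree by one. Where $J$ is a complete intersection of codimension $c$, the composite of $c$ such operators is a determinant. If the operators come from a basis of $N$, we show that the composite stays invertible across the bad locus. Its last factor is then surjective, and this produces generators of $J$. The determinant identity is familiar from the description of fundamental classes by products of derivatives of a resolution \cite{AL}. To dispense with the Cohen--Macaulay hypothesis we take coefficients in a big Cohen--Macaulay module.

The third section treats two applications. The first concerns the complete intersection locus. It gives the conjecture in depth at most two, a purity statement, and a characterization of local complete intersections by the Aluffi algebra of \cite{RS}. The second concerns split normal bundles. Theorem~\ref{projective} shows that the answer is yes for projectively normal varieties. Theorem~\ref{curves} gives, in characteristic zero and for all $3\leq a\leq b$, a smooth connected curve in $\pp^3$ with normal bundle $\OO(a)\oplus\OO(b)$ which is not a complete intersection. It also gives such curves in every positive characteristic.

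\section{Generalities on normal modules}

All rings are Noetherian. In this section and the next, $(R,\fm)$ is a local ring, $J\subset R$ is a proper ideal and $A=R/J$. The {\em normal module} of $J$ is
$$N=\Hom_A(J/J^2,A)=\Hom_R(J,A).$$
We call $J$ a {\em complete intersection} if it is generated by a regular sequence, possibly empty. If $f_1,\ldots,f_c$ is such a sequence, then $J/J^2$ is free on the classes of the $f_j$, and $N$ is free of rank $c$.

The formation of $N$ commutes with localization. A free presentation $R^t\to R^s\to J\to 0$ yields an exact sequence
\begin{equation}\label{kernel}
0\to N\lar A^s\lar A^t,
\end{equation}
so that $\depth N\geq\min\{2,\depth A\}$.

Besides the Auslander--Buchsbaum formula, we use the following results.
\begin{enumerate}
\item[(A)] A nonzero ideal of finite projective dimension in a local ring contains a nonzerodivisor \cite[Corollary 1.4.7]{BH}.
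\item[(B)] One has $\depth R\leq\grade J+\dim A$ \cite[Theorem 17.1]{Mat}.
\item[(C)] The ring $A$ has a {\em big Cohen--Macaulay module}. This is an $A$-module $B$, not necessarily finitely generated, such that $B\neq\fm B$ and some system of parameters of $A$ is a regular sequence on $B$. The result is due to Hochster \cite{Ho} in equal characteristic and to Andr\'e \cite{An} in general. For such a module, $H^j_\fm(B)=0$ for $j<\dim A$.
\end{enumerate}
If $A$ is Cohen--Macaulay, one may take $B=A$ in (C).

We say that a module is {\em $\fm$-torsion} if each of its elements is killed by a power of $\fm$. Equivalently, it vanishes at every nonmaximal prime.

\begin{Lemma}\label{acyclicity}
Let $K\colon 0\to K_s\to\cdots\to K_0\to 0$ be a complex of arbitrary $R$-modules, and let $c,d$ be integers with $s\leq c+d-2$. Suppose that $H^j_\fm(K_i)=0$ for all $i$ and all $j<d$, and that $H_i(K)$ is $\fm$-torsion for $i>c$. Then
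$$H^0_\fm(H_c(K))=H^1_\fm(H_c(K))=0.$$
\end{Lemma}

\demo
Write $\hh^l_\fm(K)$ for the local hypercohomology, with $K_i$ placed in cohomological degree $-i$. The spectral sequence $H^j_\fm(K_i)\Rightarrow\hh^{j-i}_\fm(K)$ shows that $\hh^l_\fm(K)=0$ for $l<d-s$. Since $d-s\geq 2-c$, we get
\begin{equation}\label{vanishing}
\hh^l_\fm(K)=0\quad\text{for } l\leq 1-c.
\end{equation}

Let $h$ be an integer such that $H_i(K)=0$ for $i>h$. Truncation gives an exact triangle $H_h(K)[h]\to K\to K'$, where $K'$ has no cohomology in degrees $\leq -h$. Hence $\hh^l_\fm(K')=0$ for $l\leq-h$, and therefore
$$H^0_\fm(H_h(K))\simeq\hh^{-h}_\fm(K),\qquad H^1_\fm(H_h(K))\hookrightarrow\hh^{1-h}_\fm(K).$$
If $h>c$, the first relation and (\ref{vanishing}) give $H_h(K)=H^0_\fm(H_h(K))=0$. By descending induction we may thus take $h=c$, and (\ref{vanishing}) yields the assertion.
\qed

\medskip

The next lemma reduces our problem to a surjectivity statement.

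\begin{Lemma}\label{descent}
Suppose that $\pd_RJ<\infty$ and that $N$ is free with basis $\nu_1,\ldots,\nu_c$. If the map $\alpha=(\nu_1,\ldots,\nu_c)\colon J\to A^c$ is surjective, then $J$ is generated by a regular sequence of length $c$.
\end{Lemma}

\demo
We induct on $c$. If $J\neq 0$, then $\Supp J=\Spec R$ by (A), so $\Ass_R N=\Supp J\cap\Ass_RA$ is not empty. Thus $c=0$ forces $J=0$.

Let $c\geq 1$. The ideal $J$ is contained in no associated prime of $R$, by (A), and it is not contained in the ideal $\alpha^{-1}(\fm A^c)$. By prime avoidance there is a nonzerodivisor $f\in J$ with $\alpha(f)\notin\fm A^c$. After a change of basis of $N$ we may assume that $\nu_1(f)=1$ and $\nu_i(f)=0$ for $i>1$.

Set $\overline R=R/(f)$ and $\overline J=J/(f)$. Since $f$ is regular on $R$ and on $J$, the module $J/fJ$ has finite projective dimension over $\overline R$. The sequence
$$0\to A\stackrel{f}{\lar}J/fJ\lar\overline J\to 0$$
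is exact and is split by $\nu_1$. Hence $\overline J$ has finite projective dimension over $\overline R$. Its normal module is $\{\nu\in N\,|\,\nu(f)=0\}$. This module is free on $\nu_2,\ldots,\nu_c$, and these elements map $\overline J$ onto $A^{c-1}$. By induction $\overline J$ is generated by a regular sequence of length $c-1$.
\qed

\section{The operators and the main theorem}

Let $B$ be an $A$-module. Since $JB=0$, the connecting maps of the sequence $0\to J\to R\to A\to 0$ are isomorphisms $\Tor^R_i(A,B)\simeq\Tor^R_{i-1}(J,B)$ for all $i\geq 1$.

\begin{Definition}
For $\nu\in N=\Hom_R(J,A)$ and $i\geq 1$, let $\nu^B$ be the composite
$$\Tor^R_i(A,B)\simeq\Tor^R_{i-1}(J,B)\xrightarrow{\ \Tor(\nu,B)\ }\Tor^R_{i-1}(A,B).$$
For $\nu_1,\ldots,\nu_c\in N$, with $c\geq1$, set
$$\pi^B(\nu_1,\ldots,\nu_c)=\nu_1^B\circ\cdots\circ\nu_c^B\colon\ \Tor^R_c(A,B)\lar\Tor_0^R(A,B)=B.$$
\end{Definition}

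Up to sign, $\nu^B$ is the action of the class in $\Ext^1_R(A,A)$ that corresponds to $\nu$. These maps commute with localization. We need two further properties.

\begin{Lemma}\label{operators}
Write $\pi=\pi^B(\nu_1,\ldots,\nu_c)$.
\begin{enumerate}
\item[{\rm (a)}] The image of $\pi$ is contained in $\nu_1(J)B$.
\item[{\rm (b)}] Suppose that $J$ is generated by a regular sequence $f_1,\ldots,f_c$. Then $\Tor_i^R(A,B)=0$ for $i>c$, and there is an isomorphism $\Tor^R_c(A,B)\simeq B$ under which $\pi$ is multiplication by $\pm\det(\nu_i(f_j))$.
\end{enumerate}
\end{Lemma}

\demo
(a) The last factor of $\pi$ is the map $J\otimes_RB\to B$ given by $f\otimes b\mapsto\nu_1(f)b$.

(b) Resolve $A$ by the Koszul complex $\bigwedge R^c$, whose differential $\partial$ is contraction by the linear form $e_j\mapsto f_j$. Then $\Tor^R_i(A,B)=\bigwedge^iR^c\otimes_RB$.

Given $\nu\in N$, choose $a_j\in R$ lifting $\nu(f_j)$, and let $\iota$ be contraction by $e_j\mapsto a_j$. It anticommutes with $\partial$. The part of the Koszul complex in degrees $\geq1$ resolves $J$, and, up to a sign in each degree, $\iota$ is a map of resolutions lifting $\nu\colon J\to A$. Hence $\nu^B=\pm\iota\otimes B$. Finally, the composite of $c$ contractions sends $e_1\wedge\cdots\wedge e_c$ to the determinant of the corresponding linear forms, up to sign.
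\qed

\medskip

The core of the argument is the following statement.

\begin{Proposition}\label{core}
Suppose that $\pd_RA<\infty$ and $\depth A\geq 2$. Let $\nu_1,\ldots,\nu_c\in N$, with $c\geq1$. Assume that, for every nonmaximal prime $\fp\supset J$, the ideal $J_\fp$ is generated by a regular sequence of length $c$ and $\nu_1,\ldots,\nu_c$ is a basis of $N_\fp$. Then $\nu_1(J)=A$.
\end{Proposition}

\demo
Set $d=\dim A\geq2$. Let $B$ be a big Cohen--Macaulay $A$-module and put $H=\Tor_c^R(A,B)$.

\medskip

{\sc Claim 1:} $H^0_\fm(H)=H^1_\fm(H)=0$.

\smallskip

A minimal prime $\fp$ of $J$ is not maximal, so $J_\fp$ is generated by a regular sequence of length $c$. As $J_\fp$ is primary to the maximal ideal of $R_\fp$, we have $\grade J\leq\depth R_\fp=c$. By (B) and the Auslander--Buchsbaum formula,
$$s:=\pd_RA=\depth R-\depth A\leq c+d-2.$$

Let $F$ be the minimal free resolution of $A$ over $R$ and set $K=F\otimes_RB$. The terms of $K$ are finite direct sums of copies of $B$, so their local cohomology vanishes in degrees less than $d$. For $i>c$, the module $H_i(K)=\Tor_i^R(A,B)$ vanishes at the primes not containing $J$. By Lemma~\ref{operators}(b) it also vanishes at the nonmaximal primes containing $J$. So it is $\fm$-torsion, and Lemma~\ref{acyclicity} applies.

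\medskip

{\sc Claim 2:} The map $\pi=\pi^B(\nu_1,\ldots,\nu_c)\colon H\to B$ is bijective.

\smallskip

Let $\fp\supset J$ be a nonmaximal prime and let $f_1,\ldots,f_c$ be a regular sequence generating $J_\fp$. Since the $\nu_i$ form a basis of the dual of $J_\fp/J_\fp^2$, the element $\det(\nu_i(f_j))$ is a unit of $A_\fp$. By Lemma~\ref{operators}(b), $\pi_\fp$ is bijective. Thus the kernel and the cokernel $C$ of $\pi$ are $\fm$-torsion.

The kernel lies in $H^0_\fm(H)=0$. The sequence $0\to H\to B\to C\to0$ then yields an exact sequence
$$H^0_\fm(B)\lar C\lar H^1_\fm(H).$$
The left term vanishes because $d>0$, and the right term vanishes by Claim~1. Hence $C=0$.

\medskip

By Claim 2 and Lemma~\ref{operators}(a), $B=\nu_1(J)B$. Since $B\neq\fm B$, the ideal $\nu_1(J)$ is all of $A$.
\qed

\begin{Theorem}\label{main}
Let $R$ be a Noetherian local ring and let $J\subset R$ be a proper ideal of finite projective dimension. If the normal module of $J$ is free of rank $c$ over $R/J$, then $J$ is generated by a regular sequence of length $c$.
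\end{Theorem}

\demo
We induct on $\dim A$. Let $\nu_1,\ldots,\nu_c$ be a basis of $N$ and set $\alpha=(\nu_1,\ldots,\nu_c)\colon J\to A^c$. By Lemma~\ref{descent} it suffices to show that $\alpha$ is surjective. Suppose it is not, so that in particular $c\geq1$.

We first show that $\depth A\geq2$; this also takes care of the start of the induction. Let $Q$ and $C\neq0$ be the image and the cokernel of $\alpha$, and write $(-)^*=\Hom_A(-,A)$. The composite $(A^c)^*\to Q^*\to N$ is bijective by the choice of the $\nu_i$, and the second map is injective. Hence the first map is bijective. The exact sequence
$$0\to C^*\lar(A^c)^*\lar Q^*\lar\Ext^1_A(C,A)\to0$$
shows that $C^*=\Ext^1_A(C,A)=0$. Therefore the annihilator of $C$, which is a proper ideal, contains an $A$-regular sequence of length two.

Next, the image of $Q$ in $(A/\fm A)^c$ lies in a hyperplane, by Nakayama's lemma. After a change of basis of $N$ we may thus assume that $\nu_1(J)\subset\fm A$.

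For each nonmaximal prime $\fp\supset J$, the ideal $J_\fp$ has finite projective dimension and its normal module is free on $\nu_1,\ldots,\nu_c$. By induction, $J_\fp$ is generated by a regular sequence of length $c$. Now Proposition~\ref{core} gives $\nu_1(J)=A$, a contradiction.
\qed

\section{Two applications}

\subsection{The complete intersection locus}

In this part $R$ need not be local. We assume that $J_\fp$ has finite projective dimension for every prime $\fp$, as is automatic when $R$ is regular. As before, $A=R/J$ and $N=\Hom_R(J,A)$.

\begin{Corollary}\label{locus}
Let $\fp\supset J$ be a prime.
\begin{enumerate}
\item[{\rm (a)}] $J_\fp$ is a complete intersection if and only if $N_\fp$ is free.
\item[{\rm (b)}] If $N_\fp$ has finite projective dimension over $A_\fp$ and $\depth A_\fp\leq2$, then $J_\fp$ is a complete intersection.
\end{enumerate}
In particular, Vasconcelos' conjecture holds for local rings $A$ of depth at most two.
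\end{Corollary}

\demo
Item (a) is Theorem~\ref{main}. In (b) we have $\depth N_\fp\geq\depth A_\fp$ by (\ref{kernel}), so $N_\fp$ is free by the Auslander--Buchsbaum formula.
\qed

\medskip

The theorem can also be read as a purity statement.

\begin{Corollary}\label{purity}
Let $U\subset\Spec A$ be an open set containing every prime $\fp$ with $\depth A_\fp\leq1$. If $N|_U$ is the restriction of a vector bundle on $\Spec A$, then $J$ is locally a complete intersection.
\end{Corollary}

\demo
The complement of $U$ is defined by an ideal of grade at least two, so $A=\Gamma(U,\OO)$. By (\ref{kernel}), $N=\Gamma(U,N)$, and the same holds for every finitely generated projective module. Hence $N$ is projective.
\qed

\medskip

Ferrand's criterion \cite{Fe} says that a reduced affine algebra over a perfect field is locally a complete intersection if its module of differentials has projective dimension at most one. For normal rings the torsion may now be discarded.

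\begin{Corollary}
Let $A$ be a normal domain of finite type over a perfect field $k$, and let $\overline\Omega$ be the quotient of $\Omega_{A/k}$ by its torsion. If $\pd_A\overline\Omega\leq1$, then $A$ is locally a complete intersection.
\end{Corollary}

\demo
Write $A=k[x_1,\ldots,x_n]/J$. The kernel $P$ of the natural surjection $A^n\to\overline\Omega$ is projective, and the Jacobian map $J/J^2\to P$ is bijective on the smooth locus $U$. Hence $N$ and $P^*$ agree on $U$. By normality, $U$ contains all primes of depth at most one, so Corollary~\ref{purity} applies.
\qed

\medskip

We now return to the algebra of \cite{RS}. Let $R$ be a polynomial ring over a field. Embed $N$ in $A^s$ as in (\ref{kernel}), and let $\mathbf E$ be its inverse image in $\mathbf F=R^s$. By \cite[Lemma 2.5]{RS}, the Aluffi algebra of $N$ is
$$\mathcal A=\mathcal R_R(\mathbf E)/(J,J\mathbf F),$$
with $J$ in degree zero and $J\mathbf F$ in degree one. Here the Rees algebra $\mathcal R_R(\mathbf E)$ is the $R$-subalgebra of the symmetric algebra $\mathcal S_R(\mathbf F)$ generated by $\mathbf E$.

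\begin{Corollary}
The Aluffi algebra of the normal module is flat over $A$ if and only if $J$ is locally a complete intersection.
\end{Corollary}

\demo
The degree one part of $\mathcal A$ is $\mathbf E/J\mathbf F=N$. So if $\mathcal A$ is flat, then $N$ is projective and Theorem~\ref{main} applies.

Conversely, if $J$ is locally a complete intersection, then $N$ is a direct summand of $A^s$. The composite $\mathcal S_A(N)\twoheadrightarrow\mathcal A\to\mathcal S_A(A^s)$ is then injective. Hence $\mathcal A\simeq\mathcal S_A(N)$, which is flat.
\qed

\subsection{Split normal bundles}

Let $k$ be an algebraically closed field and let $R=k[x_0,\ldots,x_n]$ have the standard grading. For a nonempty closed subscheme $X\subset\pp^n$, write $\NN_X$ for its normal sheaf and $\Gamma_*(-)=\bigoplus_{j\in\mathbb Z}H^0(X,-(j))$.

\begin{Theorem}\label{projective}
Suppose that $R\to\Gamma_*(\OO_X)$ is surjective, as happens when $X$ is a projectively normal variety of positive dimension. If $\NN_X\simeq\bigoplus_{i=1}^c\OO_X(d_i)$, then $X$ is a complete intersection.

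In particular, a smooth connected curve in $\pp^n$ with split normal bundle is a complete intersection if and only if it is projectively normal.
\end{Theorem}

\demo
Let $J$ be the saturated ideal of $X$, so that $A=R/J=\Gamma_*(\OO_X)$. The sheaf associated to $N$ is $\NN_X$. By the graded form of (\ref{kernel}) and the left exactness of $\Gamma_*$,
$$N=\Gamma_*(\NN_X)\simeq\bigoplus_{i=1}^cA(d_i).$$
Apply Theorem~\ref{main} at the irrelevant maximal ideal. By the graded Nakayama lemma, $J$ is generated by a regular sequence of $c$ forms. For the last assertion, recall that a smooth complete intersection curve is projectively normal.
\qed

\medskip

It remains to decide whether projective normality is automatic for such curves. It is not. The idea is that every vector bundle on the punctured affine plane is trivial, so every embedding of the punctured plane has a trivial normal bundle. We take an embedding which is weighted homogeneous and does not extend to an embedding of the plane, and we pull it back by general forms.

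\begin{Theorem}\label{curves}
Let $3\leq a\leq b$ be integers. There is a smooth connected curve $C\subset\pp^3_k$ of degree $a(a-1)(b-a+2)$ which is not linearly normal, hence is not a complete intersection, and whose normal bundle is
$$\NN_C\simeq\begin{cases}\OO_C(a)\oplus\OO_C(b)&\text{if } a-1\neq0\text{ in }k,\\ \OO_C(a-1)\oplus\OO_C(b+1)&\text{if } a-1=0\text{ in }k.\end{cases}$$
\end{Theorem}

\demo
Set $m=a-1\geq2$ and $\lambda=b-m\geq1$. Grade $k[y,z]$ by $\deg y=1$ and $\deg z=\lambda$, and consider the finite map
$$\gamma\colon\af^2\lar\af^4,\qquad(y,z)\longmapsto(u_1,u_2,u_3,u_4)=(z,\ yz,\ y^m,\ y^{m+1}).$$
It is homogeneous if the variables of $T=k[u_1,\ldots,u_4]$ are given the weights
$$(w_1,w_2,w_3,w_4)=(\lambda,\ \lambda+1,\ m,\ m+1).$$
One has $y=u_2/u_1$ where $z\neq0$, and $y=u_4/u_3$ where $y\neq0$. Therefore $\gamma$ maps $\af^2\setminus\{0\}$ isomorphically onto a smooth closed surface $\Sigma\subset\af^4\setminus\{0\}$.

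\medskip

{\sc Claim 1:} The conormal bundle of $\Sigma$ has a basis $\omega_1,\omega_2$ of homogeneous sections. Their degrees are $a,b$ if $m\neq0$ in $k$, and $a-1,b+1$ if $m=0$ in $k$.

\smallskip

On $\Sigma$ we have
$$du_2-y\,du_1=z\,dy,\qquad du_3=my^{m-1}dy,\qquad du_4=(m+1)y^mdy.$$
If $m\neq0$ in $k$, take
$$\omega_1=m\,du_4-(m+1)y\,du_3,\qquad\omega_2=z\,du_3-my^{m-1}(du_2-y\,du_1).$$
These are conormal vectors of degrees $m+1=a$ and $m+\lambda=b$. In $\omega_1\wedge\omega_2$, the coefficients of $du_4\wedge du_3$ and $du_4\wedge du_2$ are $mz$ and $-m^2y^{m-1}$.

If $m=0$ in $k$, take
$$\omega_1=du_3,\qquad\omega_2=z\,du_4-y^m(du_2-y\,du_1).$$
These are conormal vectors of degrees $a-1$ and $b+1$. In $\omega_1\wedge\omega_2$, the coefficients of $du_3\wedge du_4$ and $du_3\wedge du_2$ are $z$ and $-y^m$.

In both cases $\omega_1\wedge\omega_2$ vanishes nowhere on $\Sigma$, which proves the claim.

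\medskip

Now let $R=k[x_0,\ldots,x_3]$ and $V=\bigoplus_{i=1}^4R_{w_i}$. An element $g=(g_1,\ldots,g_4)$ of $V$ is a homogeneous map $\af^4\to\af^4$.

\medskip

{\sc Claim 2:} For general $g\in V$, one has $g^{-1}(0)=\{0\}$ and $g$ is transversal to $\Sigma$.

\smallskip

By homogeneity, it suffices to show that the restriction of $g$ to each hyperplane $\{x_i=1\}\simeq\af^3$ avoids $0$ and is transversal to $\Sigma$. Fix a point $P$ of such a hyperplane. Since all $w_i\geq1$, the linear map
$$V\lar k^4\times\Hom(k^3,k^4),\qquad g\longmapsto(g(P),d_Pg)$$
is surjective. The condition $g(P)=0$ thus has codimension $4$ in $V$.

Transversality fails at $P$ when $g(P)\in\Sigma$ and the induced map from $k^3$ to the two-dimensional normal space of $\Sigma$ is not onto. Each of these two conditions has codimension $2$, and they bear on different factors, so together they have codimension $4$. As $P$ varies in dimension $3$, a general $g$ has no bad point. This count is valid in every characteristic.

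\medskip

Fix such a $g$. The scheme $g^{-1}(\Sigma)$ is the punctured cone over a closed subscheme $C\subset\pp^3$. By transversality it is smooth of codimension two, and its conormal bundle has the homogeneous basis $g^*\omega_1,g^*\omega_2$. Hence $C$ is a smooth curve with the stated normal bundle.

\medskip

{\sc Claim 3:} $C$ is nonempty and connected, has the stated degree, and is not linearly normal.

\smallskip

The forms $g_1,\ldots,g_4$ are a system of parameters of $R$, so $R$ is a finite free graded module over $T$ via $u_i\mapsto g_i$. Consequently
$$D=R\otimes_Tk[y,z]$$
is a finite free graded module over $k[y,z]$. It is thus a Cohen--Macaulay ring of dimension two, with $D_0=k$. It is finite over $R$, and its punctured spectrum is $g^{-1}(\Sigma)$. Since $D$ has depth two, it follows that $D=\Gamma_*(\OO_C)$. In particular $H^0(C,\OO_C)=k$, so $C$ is nonempty and connected.

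The Hilbert series of $D$ is
$$\frac{\prod_{i=1}^4(1-t^{w_i})}{(1-t)^5(1-t^\lambda)}.$$
Hence $\deg C=w_1w_2w_3w_4/\lambda=a(a-1)(b-a+2)$. Finally,
$$D/(x_0,\ldots,x_3)D=k[y,z]/(z,yz,y^m,y^{m+1})=k[y]/(y^m).$$
This is nonzero in degree one because $m\geq2$. So the section $y\in H^0(C,\OO_C(1))$ does not come from $R_1$.
\qed

\medskip

We end with two remarks and two examples.

\begin{Remark}
The construction works in $\pp^n$ for every $n\geq3$. Replace $\Sigma$ by $\Sigma\times\{0\}\subset\af^{n+1}$, and give the $n-3$ new coordinates arbitrary weights $d_i\geq2$. Their differentials complete the basis of Claim 1, and the bad conditions of Claim 2 have codimension $n+1$. The result is a nondegenerate smooth connected curve which is not a complete intersection, and whose normal bundle has the additional summands $\OO_C(d_i)$.

One may also multiply all weights by an integer $e$. The ring $D$ is generated over $R$ by the powers of $y$, which now has degree $e$. Thus $R_j\to H^0(C,\OO_C(j))$ is onto for $j<e$ and is not onto for $j=e$. So in Theorem~\ref{projective} it is not enough to assume surjectivity up to any fixed degree.
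\end{Remark}

\begin{Remark}
By Corollary~\ref{locus}, a counterexample to Vasconcelos' conjecture must have $\depth A\geq3$ and $0<\pd_AN<\infty$. Localizing, one may assume that $J$ is a complete intersection on the punctured spectrum of $A$. The normal bundle there is then nontrivial, since otherwise Corollary~\ref{purity} would apply. Hence no elements $\nu_1,\ldots,\nu_c$ satisfy the hypothesis of Proposition~\ref{core}, and the present argument stops at this point.
\end{Remark}

\begin{Example}(A curve of degree $12$ and genus $13$)

Take $a=b=3$ and suppose that $k$ does not have characteristic two. Let $\ell,r,q,h$ be general forms in $x_0,\ldots,x_3$ of degrees $1,2,2,3$. The curve $C$ is the isomorphic image of the complete intersection
$$y^2=q,\qquad y\ell=r,\qquad y^3=h$$
in $\pp^4$, under the projection that forgets $y$. It has degree $12$ and canonical bundle $\OO_C(2)$, so its genus is $13$.

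The splitting can be checked directly. Differentiating the three equations with respect to $y$ gives an exact sequence
$$0\to\OO_C(1)\xrightarrow{\ (2y,\ \ell,\ 3y^2)\ }\OO_C(2)\oplus\OO_C(2)\oplus\OO_C(3)\lar\NN_C\to0.$$
The third entry is a multiple of the first, so an automorphism of the middle term makes it zero. The first two entries have no common zero on $C$. Hence $\NN_C\simeq\OO_C(3)\oplus\OO_C(3)$, whereas a complete intersection of two cubics has degree $9$.
\end{Example}

\begin{Example}(A plane in the quadric cone)

Let $R=k[[x,y,z,w]]/(xy-zw)$ and $J=(x,z)$, so that $A=k[[y,w]]$. The conormal module is isomorphic to the maximal ideal of $A$, and so $N\simeq A$. Yet $J$ is not principal. Thus the hypothesis $\pd_RJ<\infty$ cannot be dropped from Theorem~\ref{main}, although it is not needed for any of the constructions that precede Proposition~\ref{core} in Section 2.
\end{Example}

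\end{document}
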